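\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks

\newcommand{\rn}{\mathbb R^N}
\newcommand{\pl}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\lm}{\lambda}
\newcommand{\dl}{\delta}
\newcommand{\sig}{\sigma}
\newcommand{\dvg}{\operatorname{div}}
\newcommand{\A}{\mathbf A}
\newcommand{\B}{\mathbf B}
\newcommand{\n}{\mathbf n}
\newcommand{\one}{\mathbf 1}
\newcommand{\m}{\mathfrak m}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\title[The interface in degenerate phase transitions]{Sharp partial regularity of the interface\\ in degenerate phase transitions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove partial regularity of the free boundary for melting solutions to the $N$-dimensional Stefan problem with $p$-degenerate diffusion, $p>2$, with one or two phases. In the initially solid region, the interface is a $C^{1,\alpha}$ hypersurface on which the Stefan condition holds pointwise, except on a closed set whose spatial projection has Hausdorff dimension at most $N-1$. The bound is sharp. No flatness or non-degeneracy is assumed, and the result covers the one-phase Cauchy problem with arbitrary bounded, compactly supported data.
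\end{abstract}

\maketitle

\section{Introduction}

The weak formulation of the Stefan problem removes the interface from the equations. This makes existence easy and leaves open whether the solution describes a moving surface at all. We study this question for
\begin{equation}\label{stefan}
\pl_t(u+\nu\chi)=\Delta_pu:=\dvg(|Du|^{p-2}Du)\quad\text{weakly in }E_T=E\times(0,T),
\end{equation}
where $p>2$, $\nu>0$, and $E\subset\rn$ is open, $N\ge2$. The liquid fraction $\chi\in[0,1]$ equals $1$ where the temperature $u$ is positive and $0$ where it is negative. If the interface $\Gamma=\pl[u>0]\cap E_T$ is smooth, then its normal velocity $\mathsf v$ towards the solid and the one-sided gradients $D^\pm u$ satisfy
\begin{equation}\label{condition}
\nu\,\mathsf v=|D^+u|^{p-1}-|D^-u|^{p-1}.
\end{equation}

The regularity theory for $p>2$ has concentrated on the temperature. Its continuity, known for $p=2$ since \cite{CE,DB82}, was proved by Urbano \cite{Urb} and quantified by Baroni, Kuusi and Urbano \cite{BKU}. Gianazza, Liao and Urbano \cite{GLU} improved the modulus for $p\ge N$, and named the regularity of $\Gamma$ as a motivation for such estimates. In view of these results, we include the continuity of $u$ in the notion of solution.

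Much more is known about $\Gamma$ when $p=2$. With one phase, $\int u\,dt$ solves an obstacle problem. This is the basis of Caffarelli's regularity theorem \cite{Caf} and of the sharp estimate of the singular set by Figalli, Ros-Oton and Serra \cite{FRS}. With two phases, Athanasopoulos, Caffarelli and Salsa \cite{ACS1,ACS2} treated non-degenerate Lipschitz interfaces and flat interfaces. Perturbative proofs for flat one-phase interfaces are due to De Silva, Forcillo and Savin \cite{DFS} and, for fully nonlinear operators, to Wang \cite{Wang}. The corresponding linearized two-phase problem was recently analysed in \cite{FGJ}.

When $p\ne2$, integration in time does not produce an equation. There are results on the stationary continuous casting problem \cite{Kar}, but we know of no published result showing that a weak solution to \eqref{stefan} with general data has any regular free boundary point. We show that, during melting, almost every particle of the solid melts at a regular point, and we find the optimal dimension of the exceptional set.

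We call a solution \emph{melting} if one of the following holds:
\begin{itemize}
\item[(M1)] $u$ and $\chi$ are non-decreasing in time;
\item[(M2)] $u\ge0$ and, locally in $E_T$, $\pl_tu\ge-Ku$ for some constant $K\ge0$.
\end{itemize}
The first condition allows two phases, and describes for instance a cold solid heated from the walls. The second is automatic in the one-phase Cauchy problem.

A point of $\Gamma$ is \emph{regular} if, near it and after a rotation in space, $\Gamma$ is a graph $x_N=g(x',t)$ of class $C^{1,\alpha}$ in $(x',t)$ for some $\alpha>0$, with $u>0$ above and $\chi=0$ below, and the gradients $D^+u\ne0$ and $D^-u$ exist on the graph, are H\"older continuous along it, and satisfy \eqref{condition}. The other points of $\Gamma$ are \emph{singular}. They form a relatively closed set. The \emph{initially solid region} is the open set
\[
\Omega=\{x\in E:\ \chi=0\text{ a.e.\ in }B_r(x)\times(0,t)\text{ for some }r,t>0\}.
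\]

\begin{theorem}\label{main}
Let $p>2$ and let $(u,\chi)$ be a melting, local weak solution to \eqref{stefan}. Let $\Sigma$ be the set of singular points in $\Omega\times(0,T)$. Then
\[
\dim_{\mathcal H}\{x\in\Omega:\ (x,t)\in\Sigma\text{ for some }t\}\le N-1.
\]
For every $p>2$ and $N\ge2$, there is a solution for which equality holds.
\end{theorem}

Note that the singular points of all times are counted together, while the interface sweeps out an $N$-dimensional region. For the Cauchy problem we obtain the following.

\begin{theorem}\label{cauchy}
Let $p>2$ and let $(u,\chi)$ be a bounded solution to \eqref{stefan} in $\rn\times(0,T)$, with bounded support and $u\ge0$. Assume that $u+\nu\chi\to e_o$ in $L^1$ as $t\downarrow0$.

\noindent\textbf{(I)} The solution is melting and $\Omega\supset\rn\setminus\operatorname{supp}e_o$. Hence Theorem~\ref{main} applies, with no regularity assumption on $e_o$.

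\noindent\textbf{(II)} Suppose that $e_o=g_++\nu\one_{[g>0]}$, where $g\in C^2(\rn)$ equals $-1$ outside a ball, and $Dg\ne0$, $\Delta_pg>0$ on $[g=0]$. Then the set of all singular points has dimension at most $N-1$ in $\mathbb R^{N+1}$. For a.e.\ $t$, its slice at time $t$ has dimension at most $N-2$.
\end{theorem}

We do not obtain partial regularity for two-phase solutions in which melting and freezing coexist. Only the flatness criterion, Proposition~\ref{flat}, is proved in that generality.

\subsection{New ideas}
We replace the obstacle problem by the $L^1$-contraction. The $L^1$-distance between a solution and a translate of it is dissipated where the two cross, and the loss is recorded by the defect measure in Kato's inequality. Proposition~\ref{budget} shows that translations of length $r$, combined with any small delay in time, lose at most $Cr$ on average. Hence only about $r^{1-N}$ balls of radius $r$ can carry a loss comparable with their volume. Outside a set of dimension $N-1$, a blow-up therefore never crosses its translates. We show that this forces it to be a planar front with constant slopes, and an improvement of flatness concludes the proof. No regularity of the flux is available to localize the contraction. We let the length of the translation vary in space instead, and average the resulting error.

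Several ingredients come from earlier work. Kato's inequality is proved by Carrillo's doubling of variables \cite{Car}. Blowing up where a dissipation measure is small is familiar from conservation laws \cite{DOW}, and localized translations are used for stable sets in \cite{CSV}. Approximation by planes with time-dependent slopes is taken from \cite{DFS}, and the separate treatment of a weak phase follows the elliptic theory in \cite{DFSal}.

\subsection{Plan of the paper}
Section~\ref{S2} collects the preliminary results. The estimate for translates is proved in Section~\ref{S3}, and the flatness criterion in Section~\ref{S4}. Section~\ref{S5} contains the proof of the dimension bound. Theorem~\ref{cauchy} and sharpness are proved in Section~\ref{S6}. Two appendices contain estimates used in Section~\ref{S4}.

\section{Preliminary results}\label{S2}

\subsection{Notation and definitions}
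We write $\A(\xi)=|\xi|^{p-2}\xi$, $u_\pm=\max\{\pm u,0\}$, $x=(x',x_N)$ and $Q_R=B_R\times(-R,0]$. A pair $(u,\chi)$ is \emph{admissible} if $u$ is continuous, $Du\in L^p_{\rm loc}$, and $\one_{[u>0]}\le\chi\le\one_{[u\ge0]}$ a.e. After a change of the time unit, \eqref{stefan} becomes
\begin{equation}\label{S}
\pl_te=\Delta_pu,\qquad e=\lm u+\chi,
\end{equation}
with $\lm=1/\nu$. An admissible pair is a \emph{solution} (\emph{sub-solution}, \emph{super-solution}) if \eqref{S} holds in distributions with $=$ ($\le$, $\ge$). The \emph{enthalpy} $e$ determines the pair: $\chi=\min\{e_+,1\}$ and $u=\varphi(e)$, where $\varphi$ is non-decreasing and vanishes exactly on $[0,1]$. If $\tau m^{p-1}=r^p$, then
\begin{equation}\label{scaling}
\big(m^{-1}u(rx,\tau t),\ \chi(rx,\tau t)\big)\quad\text{solves \eqref{S} with $\lm m$ in place of $\lm$.}
\end{equation}

We use the Caccioppoli, supremum and Harnack estimates for $\Delta_p$ with bounded right-hand side, and the following facts from \cite{HKM}. A locally bounded $p$-subharmonic function is upper semicontinuous, and every point is a Lebesgue point. A locally bounded increasing limit of such functions agrees with a $p$-subharmonic function outside a set of zero $p$-capacity. A closed set of zero $p$-capacity does not disconnect a domain.

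\subsection{Kato's inequality}
For admissible pairs with temperatures $v,u$ and enthalpies $f,e$, define the distribution
\begin{equation}\label{defect}
\m=\dvg\big(\one_{[v>u]}(\A(Dv)-\A(Du))\big)-\pl_t(f-e)_+.
\end{equation}
Let $H_\eta$ be smooth and non-decreasing, equal to $0$ on $(-\infty,0]$ and to $1$ on $[\eta,\infty)$. Let $\omega_\rho$ be a product of mollifiers of width $\rho$ in $x$ and in $t$, and write $X=(x,t)$, $Y=(y,s)$.

\begin{lemma}\label{kato}
Suppose that $\pl_te\ge\Delta_pu$ and $\pl_tf\le\dvg\B+b$, where $0\le b\in L^1_{\rm loc}$ and $|\B-\A(Dv)|\le\eps(x)|Dv|^{p-1}$, with $\sup\eps$ small in terms of $p$. If $0\le\phi\in C_o^\infty$ and $\eps D\phi\equiv0$, then
\[
\m(\phi)\ge-\iint b\phi-C\liminf_{\rho\to0}\liminf_{\eta\to0}\mathcal E_{\rho,\eta}(\phi),
\]
where
\[
\mathcal E_{\rho,\eta}(\phi)=\iint\eps(y)^2H_\eta'\big(v(Y)-u(X)\big)|Du(X)|^p\phi(Y)\,\omega_\rho(X-Y)\,dX\,dY.
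\]
\end{lemma}

\begin{proof}
We claim that, for $k\in\mathbb R$, $c=\varphi(k)$ and $0\le\psi\in C_o^\infty$,
\begin{equation}\label{entropy}
\iint(f-k)_+\pl_t\psi-\one_{[v>c]}\B\cdot D\psi+b\psi\ \ge\ \one_{\{c\ne0\}}\limsup_{\eta\to0}\iint H'_\eta(v-c)\,\B\cdot Dv\,\psi.
\end{equation}
For $k\notin[0,1)$, test with a Steklov average of $H_\eta(v-c)\psi$ and use the convexity of $f\mapsto\int_k^fH_\eta(\varphi-c)$. This also shows that the non-negative integrals on the right are bounded, uniformly in $\eta$ and for bounded $k$. For $k=0$, use $H_\eta(v+\eta)\psi$ and note that $\B=0$ a.e.\ on $[v=0]$. The cases $k=1$ and $k=0$ say that
\[
\mu:=\dvg(\one_{[v>0]}\B)+b-\lm\pl_tv_+\ge0\quad\text{and}\quad\pl_t\tilde\chi\le\mu,
\]
where $\tilde\chi=f-\lm v$. By mollification, $\pl_t(\tilde\chi-k)_+\le\mu$. This is \eqref{entropy} for $0<k<1$.

A symmetric inequality holds for $(k-e)_+$. Take $\psi=\phi(Y)\omega_\rho(X-Y)$, with $k=e(X)$ in the first inequality and $k=f(Y)$ in the second. Integrate in the remaining variable and add. With $v,f,\B,b$ evaluated at $Y$, and $u,e,\A=\A(Du)$ at $X$, we have
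\begin{align*}
\iint H_\eta(v-u)\,\B\cdot D_x\psi&=\iint H'_\eta(v-u)\,\B\cdot Du\,\psi,\\
\iint H_\eta(v-u)\,\A\cdot D_y\psi&=-\iint H'_\eta(v-u)\,\A\cdot Dv\,\psi.
\end{align*}
The integrands on the right vanish a.e.\ where $uv=0$. Hence, by Fatou's lemma,
\begin{multline*}
\iint(f-e)_+(\pl_t+\pl_s)\psi-\one_{[v>u]}(\B-\A)\cdot(D_x+D_y)\psi+b\psi\\
\ge\limsup_{\eta\to0}\iint_{[uv\ne0]}H'_\eta(v-u)(\B-\A)\cdot(Dv-Du)\,\psi.
\end{multline*}
Now
\[
(\B-\A)\cdot(Dv-Du)\ge c_p(|Dv|+|Du|)^{p-2}|Dv-Du|^2-\eps|Dv|^{p-1}|Dv-Du|.
\]
This is non-negative if $|Dv|\ge2|Du|$, and at least $-C\eps^2|Du|^p$ otherwise. Finally let $\rho\to0$. The flux term converges, because $\B=\A(Dv)$ where $D\phi\neq0$, and $Dv=Du$ a.e.\ on $[v=u]$.
\end{proof}

In particular, $\m$ is a non-negative measure if $f$ is a sub-solution and $e$ a super-solution. The \emph{comparison principle} follows: if $f\le e$ near the lateral boundary of a bounded space-time domain, and $(f-e)_+$ tends to zero in $L^1$ at the initial time, then $f\le e$. Also, by \eqref{entropy} and its counterpart, every solution satisfies
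\begin{equation}\label{parts}
\lm\pl_tu_\pm\le\Delta_pu_\pm.
\end{equation}

\subsection{The speed of the interface}

\begin{lemma}\label{speed}
Let $(u,\chi)$ be a solution near $\overline B_r\times[t_1,t_2]$, with $\chi=0$ in $B_r$ during some time interval ending at $t_1$. Suppose that $u_+\le m$ in $\overline B_r\times[t_1,t_2]$ and
\[
(t_2-t_1)\,m^{p-1}<c_or^p,\qquad c_o=\tfrac14(8N)^{1-p}.
\]
Then $\chi=0$ in $B_{r/2}$ from $t_1$ until some time strictly after $t_2$.
\end{lemma}

\begin{proof}
Enlarge $m$ and the interval slightly, and set
\[
\bar u=2m\Big(1-\exp\big(-4N(|x|-\rho(t))/r\big)\Big)_+,\qquad\rho(t)=\tfrac34r-(8Nm/r)^{p-1}(t-t_1)>\tfrac12r.
\]
We have $\pl_t\bar u\ge0\ge\Delta_p\bar u$ in $[\bar u>0]$, the front has speed $|D\bar u|^{p-1}$, and $\bar u>m$ near $\pl B_r$. Compare with the super-solution $(\bar u,\one_{[\bar u>0]})$.
\end{proof}

\subsection{Delayed sub-solutions}\label{delay}
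Let $(u,\chi)$ be melting. We work in a compact cylinder starting at a time $t_1>0$, and put $K=0$ under (M1). Under (M2), \eqref{parts} gives $\pl_t\chi\ge0$. So, in both cases,
\begin{equation}\label{mono}
\chi\text{ and }\exp(Kt)\,u\text{ are non-decreasing in }t,\qquad\Delta_pu=\pl_te\ge-\lm Ku.
\end{equation}
For small $\sig\ge0$, set
\[
u_\sig(x,t)=\Lambda(t)\,u(x,\mathsf t(t)),\qquad e_\sig=\lm u_\sig+\chi(x,\mathsf t(t)).
\]
Under (M1) we take $\Lambda=1$ and $\mathsf t=t-\sig$. Under (M2) we take
\[
\Lambda=1-\sig\exp\big((p-1)K(t-t_1)\big),\qquad\mathsf t=t_1+\int_{t_1}^t\Lambda^{p-1}.
\]
Then \emph{$e_\sig$ is a sub-solution and $e_\sig\le e$}. This is clear under (M1). Under (M2),
\[
\pl_te_\sig-\Delta_pu_\sig=\lm\big[\Lambda'u-\Lambda^{p-1}(1-\Lambda)\pl_tu\big](x,\mathsf t)\le0.
\]
Moreover $\ln\Lambda+K(t-\mathsf t)$ is non-increasing and initially non-positive, so $u_\sig\le u$ by \eqref{mono}. In both cases, $t-\mathsf t=\sig c(t)+O(\sig^2)$, with $c$ continuous and positive for $t>t_1$.

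\section{A solution and its translates}\label{S3}

Let $(u,\chi)$ be melting. Fix a ball $B$ with $4B\Subset E$ and times $0<t_1<t_2<t_3<T$, such that $\chi=0$ in $4B$ until some time after $t_2$. Put $I=(t_2,t_3)$. Let $\m_{h,\sig}\ge0$ be the measure \eqref{defect} for $f(x,t)=e_\sig(x+h,t)$. In this section and in Section~\ref{S5}, constants may depend on the solution and on these choices.

\begin{proposition}\label{budget}
There are $C,\sig_o>0$ such that, for all small $r>0$ and all $\sig\in[0,\sig_o]$,
\[
\fint_{B_r}\Big[\m_{h,\sig}(B\times I)+\iint_{B\times I}\big(e_\sig(x+h,t)-e(x,t)\big)_+\,dx\,dt\Big]dh\le Cr.
\]
\end{proposition}

\begin{proof}
Let $\zeta$ be the square of a cutoff function in $C_o^\infty(2B)$ that equals $1$ on $B$, so that $|D\zeta|^2\le C\zeta$. For $|h|<r$, set $\Phi(x)=x+\zeta(x)h$, $f=e_\sig\circ\Phi$ and $v=u_\sig\circ\Phi$. Changing variables,
\[
\pl_tf\le\dvg\B+\B\cdot D\ln\det D\Phi,\qquad\B=D\Phi^{-1}\A(D\Phi^{-T}Dv).
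\]
So Lemma~\ref{kato} applies with $\eps=Cr|D\zeta|$ and $b=Cr|Dv|^{p-1}$.

Take $\phi_o=\xi(x)\vartheta(t)\ge0$, where $\xi\in C_o^\infty(3B)$ equals $1$ on $2B$, and $\vartheta\in C_o^\infty(t_1,T)$ is non-increasing after $t_2$, with $\vartheta\ge1$ and $\vartheta'\le-1$ on $I$. Where $D\xi\ne0$ we have $v=u_\sig\le u$, so the flux does not contribute to $\m(\phi_o)$. For $t<t_2$ we have $f-e\le\lm(u\circ\Phi-u)$, which is $O(r)$ in $L^1$. Hence
\[
\m(\phi_o)\le Cr-\iint_{B\times I}(f-e)_+.
\]
Apply Lemma~\ref{kato} to $\phi_o-\phi$, with $\phi\in C_o^\infty(B\times I;[0,1])$. Since $\m=\m_{h,\sig}$ in $B\times I$, taking the supremum over $\phi$ gives
\[
\m_{h,\sig}(B\times I)+\iint_{B\times I}(f-e)_+\le Cr+C\liminf_{\rho\to0}\liminf_{\eta\to0}\mathcal E_{\rho,\eta}(\phi_o).
\]
By Fatou's lemma, it remains to show that $\fint_{B_r}\mathcal E_{\rho,\eta}(\phi_o)\,dh\le Cr$, uniformly in $\rho$ and $\eta$.

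Test $\Delta_pu\ge-C$ with $1-H_\eta(c-u)$ times a cutoff function. For a.e.\ $t$ and all $c\in\mathbb R$,
\begin{equation}\label{level}
\int_{B_d(z)}H'_\eta(c-u)|Du|^p\,dx\le\frac Cd\int_{B_{2d}(z)}(1+|Du|^{p-1})\,dx.
\end{equation}
In the averaged error only points with $\zeta(y)>0$ matter, and there we replace $h$ by the variable $z=y+\zeta(y)h$. As $r$ is small, $\zeta(y)$ and $\zeta(z)$ differ at most by a factor $2$. With $d=\rho+2r\zeta(z)$, the spatial kernel satisfies
\[
\int\rho^{-N}\one_{[|x-y|<\rho]}\,(r\zeta(y))^{-N}\one_{[|z-y|<r\zeta(y)]}\,dy\le Cd^{-N}\one_{[|x-z|<d]}.
\]
Moreover $\eps(y)^2\le Cr^2\zeta(z)\le Crd$. Using \eqref{level} with $c=u_\sig(z,s)$, we find
\[
\fint_{B_r}\mathcal E_{\rho,\eta}(\phi_o)\,dh\le Cr\iint\fint_{B_{2d}(z)}(1+|Du|^{p-1})\,dx\,dz\,dt,
\]
where $(z,t)$ ranges in a fixed compact set. The last integral is bounded, by the maximal function theorem in $L^{p/(p-1)}$.
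\end{proof}

\section{Flat interfaces}\label{S4}

No monotonicity in time is assumed in this section.

\begin{proposition}\label{flat}
Let $a_+>0$, $a_-\ge0$ and $y=x_N+(a_+^{p-1}-a_-^{p-1})t$. There is $\eps_o>0$, depending on $\{N,p,a_\pm\}$, with the following property. If $(u,\chi)$ solves \eqref{S} in $B_1\times(-1,1)$, and
\[
\lm\le\eps_o,\qquad|u-a_+y_++a_-y_-|\le\eps_o,\qquad\chi=0\ \text{ in }[y<-\eps_o],
\]
then all points of $\Gamma$ in $B_{1/2}\times(-\frac12,\frac12)$ are regular.
\end{proposition}

A \emph{front} consists of a unit vector $\n$, Lipschitz functions $a_\pm(t)\ge0$, and a function $s(t)$ with $s'=a_-^{p-1}-a_+^{p-1}$. We write $y=x\cdot\n-s(t)$. A solution is \emph{$\eps$-flat} in $Q_R$ if, for some front,
\begin{gather}
|u_\pm-a_\pm y_\pm|\le\eps,\qquad\chi=\one_{[y>0]}\ \text{ in }[|y|>\eps],\label{F1}\\
\lm|a_\pm'|\le\eps(a_\pm+\eps)^{p-2},\qquad\lm\le\eps^p.\label{F2}
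\end{gather}
Fix $\kappa\ge1$. A phase is \emph{strong} if its slope stays in $[1/\kappa,\kappa]$. The solid is \emph{weak} if $a_-\le\dl$, with $\dl$ as in the next lemma. If the liquid is strong, \eqref{F1} and Lemma~\ref{speed} show that $|y|\le C\eps$ on $\Gamma\cap Q_R$.

\begin{lemma}\label{improve}
There are $R,C_*>1$, $\theta\in(0,2^{-p}]$ and $\dl,\bar\eps>0$, depending on $\{N,p,\kappa\}$, such that the following holds. Let $0\in\Gamma$ and let $u$ be $\eps$-flat in $Q_R$, with $\eps\le\bar\eps$. Assume that the liquid is strong and that the solid is strong or weak. Then $\theta^{-1}u(\theta x,\theta t)$, which solves \eqref{S} with parameter $\theta\lm$, is $\frac12\eps$-flat in $Q_R$. The new normal and slopes differ from $\n$ and $a_\pm(\theta t)$ by at most $C_*\eps$.
\end{lemma}

\subsection{Proof of Lemma~\ref{improve}}
Let $\n=\mathbf e_N$. We first choose a large number $L$, and then $\bar\eps$ and $\dl$. The constants $c,C$ depend only on $\{N,p,\kappa\}$. We write $o(\eps)$ for a quantity whose ratio to $\eps$ tends to zero as $\eps,\dl\to0$, with $L$ fixed. Take $R=CL$, so that $Q_R$ contains all points with $|x_j|\le3L$ for $j<N$, $|y|\le3$ and $-3L\le t\le0$. Let
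\[
\mathcal L=\Delta_{x'}+(p-1)\pl_z^2,\qquad0<z<1.
\]

\smallskip
\noindent\emph{Step 1. The linear problem in a strong phase.}
Let $v_\pm(x',t)$ be the value of $u_\pm$ at $y=\pm1$. On a time interval of length $\lm$, both $a_\pm$ and $s$ vary by at most $C\eps$. By Lemma~\ref{A1}, on such an interval and near $y=\pm1$, the function $u$ is $C\eps$-close to an affine function of $x$ in every $C^n$ norm of the variables $(x,t/\lm)$.

Let $\xi(x')$ be a cutoff function, equal to $1$ for $\max|x_j|\le L+1$ and supported in $\max|x_j|<2L$. Let $V_\pm$ be the solution, $4L$-periodic in $x'$, of
\[
\lm\pl_tV_\pm=a_\pm^{p-2}\mathcal LV_\pm,\qquad V_\pm|_{z=0}=0,\qquad V_\pm|_{z=1}=a_\pm+\xi(v_\pm-a_\pm),
\]
that is linear in $z$ at $t=-2L$. Write $V_\pm=a_\pm(z+\omega_\pm)$. By \eqref{F2}, comparison with $C\eps(2-z^2)$ gives $|V_\pm-a_\pm z|\le C\eps$. Apply the Schauder estimates in the variables $(x',z,t/\lm)$ to $V_\pm-a_\pm(\bar t)z$, near each time $\bar t\ge-L$. The spatial derivatives of $\omega_\pm$ up to order two are then at most $C\eps$ for $\max|x_j|\le L$. By odd reflection, those of any order $n$ are at most $C_n\eps$ for $z\le\frac12$ and all $x'$.

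\smallskip
\noindent\emph{Step 2. The displacement of the interface.}
With sums over the strong phases only, put
\[
k(t)=(p-1)\sum a_\pm^{p-1},\qquad F(x',t)=(p-1)\sum\pm a_\pm^{p-1}\pl_z\omega_\pm|_{z=0}.
\]
Let $G_o$ be the periodic solution of
\[
\mathcal LG_o=0,\qquad\pl_tG_o=k\,\pl_zG_o+F\ \text{ at }z=0,\qquad G_o|_{z=1}=0,\qquad G_o|_{t=-L}=0,
\]
and let $g_o=G_o|_{z=0}$. The Fourier coefficients of $g_o$ solve $\hat g_o'=-k\,\varsigma\coth\varsigma\;\hat g_o+\hat F$, where $\varsigma\sqrt{p-1}$ is the length of the frequency. Since $\varsigma\coth\varsigma\ge1$ and $|\hat F|\le C_n\eps(1+\varsigma)^{-n}$, the spatial derivatives of order $n$ of $G_o$ and $\pl_tG_o$ are at most $C_nL^N\eps$. Next let
\[
Z=\cos(z+\tfrac14)\Big[\exp(-c(t+L))+\exp(-cL)\sum_{j<N}\cosh(cx_j)\Big].
\]
For small $c$ we have $\mathcal LZ\le-cZ$, and $\pl_tZ-k\pl_zZ\ge cZ$ at $z=0$. Set
\[
G^\uparrow=G_o+L^{N+1}\eps Z,\qquad G^\downarrow=G_o-L^{N+1}\eps Z.
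\]
Where $t=-L$ or $\max|x_j|=L$ we have $Z\ge\frac18$. For large $L$ it follows that, there,
\begin{equation}\label{side}
G^\uparrow\ge\tfrac1{10}L^{N+1}\eps,\qquad G^\downarrow\le-\tfrac1{10}L^{N+1}\eps.
\end{equation}

\smallskip
\noindent\emph{Step 3. Barriers.}
For $G\in\{G_o,G^\uparrow,G^\downarrow\}$, put $w=y+G|_{z=0}$. In the domain $\max|x_j|<L$, $|w|<1$, $-L<t<0$, define $\chi^G=\one_{[w>0]}$ and, for each strong phase,
\[
u^G=a_\pm\big(y+(G\pm\omega_\pm)(x',|w|,t)\big)\quad\text{in }[\pm w>0].
\]
This function vanishes on $[w=0]$, and its gradient is $a_\pm\mathbf e_N+O(\eps)$. It also equals $\pm V_\pm+a_\pm(G-G|_{z=0})$, evaluated at $z=|w|$. Using \eqref{F2}, we find
\[
\lm\pl_tu^G=\pm a_\pm^{p-1}\mathcal L\omega_\pm+o(\eps),\qquad\Delta_pu^G=a_\pm^{p-1}\mathcal L(G\pm\omega_\pm)+o(\eps).
\]
On $[w=0]$ we have $|D^\pm u^G|=a_\pm(1+\pl_z\omega_\pm\pm\pl_zG)+o(\eps)$.

If the solid is weak, we use the profiles of Appendix~\ref{AB} in $[w<0]$. We set $u^G=-\underline\Psi(|w|,t)$ for $G=G^\uparrow$, and $u^G=-\overline\Psi(|w|,t)$ for $G=G^\downarrow$. Here $\underline\Psi$ is a sub-solution and $\overline\Psi$ a super-solution, and for a large $M=M(L)$,
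\begin{equation}\label{profiles}
0\le\underline\Psi\le(a_--M\eps)_+z,\qquad\overline\Psi\ge(a_-+M\eps)z,\qquad|\pl_z\Psi-a_-|\le4M\eps.
\end{equation}
Since $p>2$, the last bound gives $|D^-u^G|^{p-1}=a_-^{p-1}+o(\eps)$.

In either case, the velocity $\mathsf v=\pl_tw/|Dw|$ of $[w=0]$ satisfies
\[
\mathsf v-|D^+u^G|^{p-1}+|D^-u^G|^{p-1}=\pl_tG-k\pl_zG-F+o(\eps).
\]
As $Z\ge\frac14\exp(-cL)$, the strict inequalities for $Z$ absorb all errors. So $G^\uparrow$ yields a super-solution to \eqref{S}, and $G^\downarrow$ a sub-solution.

\smallskip
\noindent\emph{Step 4. Comparison.}
We check the ordering near the parabolic boundary. In a strong phase, at $|w|=1$, Step 1 gives $u=a_\pm(y\pm\omega_\pm)+o(\eps)$. So $u^G-u=a_\pm G+o(\eps)$ has the required strict sign. On the rest of the boundary, \eqref{F1}, \eqref{side} and $|\omega_\pm|\le C\eps$ order the liquid fractions and the temperatures of the strong phases.

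For a weak solid, put $b=a_-+\eps$. On a time interval of length $2^{1-p}\lm b(\bar t)^{2-p}\le\eps^2$ ending at $\bar t$, \eqref{F2} shows that $a_-$ varies by at most $\eps$, while $s$ varies by at most $C\eps^2$. By \eqref{parts}, Lemma~\ref{A2} applies to $u_-$ around each point of $[y=0]$. Together with \eqref{F1}, it gives
\[
(a_--C\eps)_+(-y-2\eps)_+\le u_-\le(a_-+C\eps)(-y+2\eps)_+.
\]
With \eqref{side} and \eqref{profiles}, this gives the ordering in $[w<0]$, if $M$ is large.

By comparison, the solution lies between the two barriers. Put $\eta=CL^{N+1}\exp(-cL)$ and $w_o=y+g_o$. For $|x'|,|t|\le1$ and $|y|\le\frac12$, we conclude that
\begin{equation}\label{trapped}
\chi=\one_{[w_o>0]}\ \text{ in }[|w_o|>\eta\eps],\qquad|u_\pm-(u^{G_o})_\pm|\le C\eta\eps\ \text{ for strong phases}.
\end{equation}

\smallskip
\noindent\emph{Step 5. The new front.}
Let $\theta=\exp(-cL/2)$ and $\rho=\theta R$. For a strong phase, put
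\[
\tilde a_\pm(t)=a_\pm(t)\,(1+\pl_z\omega_\pm\pm\pl_zG_o)(0,0,t).
\]
The equation for $\pl_zV_\pm$ gives $\lm|\tilde a_\pm'|\le C\eps$.

For a weak solid, take $\rho_1=C\rho$ such that $|x'|+|y|\le\frac12\rho_1$ in $Q_\rho$. Let $\bar t_0=0$ and $\bar t_{j+1}=\bar t_j-2^{1-p}\lm\rho_1^2\,b(\bar t_j)^{2-p}$. Lemma~\ref{A2} provides $\hat a_j\ge0$ with $|\hat a_j-a_-(\bar t_j)|\le C\eps$ and
\[
|u_--\hat a_jy_-|\le C\eps\rho^{1+\alpha_o}+o(\eps)\quad\text{for }|x'|+|y|\le\tfrac12\rho_1,\ \ \bar t_{j+1}\le t\le\bar t_j.
\]
Thus $|\hat a_{j+1}-\hat a_j|\le C\eps\rho^{\alpha_o}+o(\eps)$. The piecewise linear interpolation $\tilde a_-$ of the $\hat a_j$ satisfies $|\tilde a_--a_-|\le C\eps$ and
\[
\theta^2\lm|\tilde a_-'|\le\big(C\eps\rho^{\alpha_o}+o(\eps)\big)(\tilde a_-+\tfrac12\eps)^{p-2}.
\]

Let $\tilde\n$ be the direction of $(D_{x'}g_o(0,0),1)$, and let $\tilde s(0)=s(0)-g_o(0,0)$. The definition of a front gives
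\[
\tilde s'=\tilde a_-^{p-1}-\tilde a_+^{p-1}=s'-\pl_tg_o(0,t)+o(\eps).
\]
Hence $|\tilde y-w_o|\le CL^N\rho^2\eps+o(\eps)$ in $Q_\rho$. For a weak solid, note also that $\tilde a_-|\tilde y-y|=o(\eps)$. By \eqref{trapped} and Taylor's formula, \eqref{F1} holds in $Q_\rho$ for the new front, with $\eps$ replaced by
\[
C(\eta+L^N\rho^{1+\alpha_o})\eps+o(\eps).
\]
This is at most $\frac12\theta\eps$ if $L$ is large and then $\bar\eps,\dl$ are small. The rescaling multiplies $\lm$ by $\theta$ and $\lm|\tilde a'_\pm|$ by $\theta^2$, so \eqref{F2} holds with $\frac12\eps$ as well. \qed

\subsection{Proof of Proposition~\ref{flat}}
Choose $\kappa$ so that the non-zero slopes lie in $[2/\kappa,\kappa/2]$. Then fix a small $\eps\le\bar\eps$ with $2C_*\eps\le\min\{\dl,1/\kappa\}$. Let $\bar X=(\bar x,\bar t)$ be a point of $\Gamma$ in the smaller cylinder. If $\eps_o$ is small, the solution, centred at $\bar X$ and rescaled by $r_0=1/(2R)$, is $\eps$-flat in $Q_R$. Lemma~\ref{improve} can then be iterated indefinitely.

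Put $r_i=\theta^ir_0$. In the original variables, we obtain fronts that approximate $u$ in $\bar X+Q_{Rr_i}$ with error $2^{-i}\eps r_i$. Consecutive normals and slopes differ by at most $C2^{-i}\eps$, and $|a_{\pm,i}'|\le C2^{-i}/(\lm r_i^2)$. Comparing with the index $\lfloor i/2\rfloor$, we see that $a_{\pm,i}$ oscillates by at most $C_\lm2^{-i/2}$ on its time interval. Define $\alpha$ by $\theta^\alpha=2^{-1/2}$. Let $\bar\n$ and $\bar a_\pm$ be the limits of the normals and of the slopes at $\bar t$, and let
\[
\ell=(x-\bar x)\cdot\bar\n+(\bar a_+^{p-1}-\bar a_-^{p-1})(t-\bar t).
\]
In $\bar X+Q_r$, for small $r$, we then have
\[
|u-\bar a_+\ell_++\bar a_-\ell_-|\le C_\lm r^{1+\alpha},\qquad|\ell|\le C_\lm r^{1+\alpha}\ \text{ on }\Gamma.
\]
All the normals are close to $\mathbf e_N$. So, by flatness at every scale, each line parallel to $\mathbf e_N$ meets $\Gamma$ locally exactly once, with $u>0$ above and $\chi=0$ below. Compare the expansions at two points of $\Gamma$ in the common part of their cylinders, with $r$ equal to four times their distance. This shows that the coefficients of $\ell$ and $\bar a_\pm$ are $\alpha$-H\"older continuous along $\Gamma$. Hence the graph is $C^{1,\alpha}$, $D^\pm u=\bar a_\pm\bar\n$, and the Stefan condition holds. \qed

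\section{Proof of Theorem~\ref{main}}\label{S5}

We return to the setting of Section~\ref{S3} and fix $\dl\in(0,1)$. It suffices to show that the singular points in $B\times I$ project onto a set of dimension at most $N-1+\dl$. Indeed, countably many such cylinders cover $\Gamma\cap(\Omega\times(0,T))$.

\subsection{The exceptional set}
Enumerate the non-negative rationals as $q_1,q_2,\dots$, and let
\[
S_i=\{2^{-j}q_l:\ l\le i,\ 0\le j\le pi\}\cap[0,\sig_o].
\]
We say that $x_o\in B$ is \emph{good} if, for all large $i$ and $r=2^{-i}$,
\begin{gather}
\sum_{\sig\in S_i}\int_{|h|<i}r^{-N}\m_{rh,\sig}\big(B_{ir}(x_o)\times I\big)\,dh\le\frac1i,\label{good1}\\
\int_I\fint_{B_r(x_o)}\fint_{B_r(x_o)}|\chi(x,t)-\chi(y,t)|\,dx\,dy\,dt\le r^\dl.\label{good2}
\end{gather}
By Proposition~\ref{budget}, a disjoint family of balls $B_{ir}\subset B$ for which \eqref{good1} fails has at most $Ci^{N+4}r^{1-N}$ members. Take $\sig=0$ in the same proposition, and recall that $\chi=\min\{e_+,1\}$. This bounds the corresponding number for \eqref{good2} by $Cr^{1-N-\dl}$. So the points that are not good form a set of dimension at most $N-1+\dl$.

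Fix a good point $x_o$, and put
\[
T_r=\sup\{t:\ \chi=0\text{ in }B_r(x_o)\times(0,t)\},\qquad t_o=\lim_{r\to0}T_r>t_2.
\]
There is no point of $\Gamma$ over $x_o$ before $t_o$, so we assume that $t_o<t_3$. Our aim is to show that all points of $\Gamma$ near $(x_o,t_o)$ are regular. By Lemma~\ref{speed},
\begin{equation}\label{arrival}
(T_{r/2}-T_r)\sup_{B_r(x_o)\times[T_r,T_{r/2}]}u_+^{p-1}\ge c_or^p.
\end{equation}
In particular $(x_o,t_o)\in\Gamma$ and $u(x_o,t_o)=0$.

\subsection{Choice of the scales}
The time scale must follow the front when it is fast, and the heat flux through the solid when the front is slow.

\begin{lemma}\label{scales}
There are dyadic radii $r_k\to0$ and times $\tau_k\to0$, with $m_k=(r_k^p/\tau_k)^{1/(p-1)}\to0$, such that the functions
\[
u_k=m_k^{-1}u(x_o+r_kx,t_o+\tau_kt),\qquad\chi_k=\chi(x_o+r_kx,t_o+\tau_kt)
\]
have the following properties. The $u_k$ are uniformly bounded below on compact subsets of $\rn\times[-1,1]$. Moreover, for some $q,c\in(0,1)$, one of two alternatives holds for all $k$:
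\begin{gather}
\chi_k=0\ \text{ in $B_1$ for }t<-1,\qquad\sup_{B_1}u_k(\cdot,-q)\ge c;\label{fast}\\
\inf_{B_1}u_k(\cdot,-q)\le-c,\qquad\sup_{B_1}u_k(\cdot,t)\ge0\ \text{ for }t>-1.\label{slow}
\end{gather}
\end{lemma}

\begin{proof}
All radii are dyadic and at most a small $\bar r$, and all balls are centred at $x_o$. Put $\tau'(r)=t_o-T_r$, which tends to zero and is at least $cr^p$ by \eqref{arrival}. Let $\tau''(r)$ be the largest $\tau\le t_o-t_2$ such that
\[
\tau\sup_{B_\rho}u_-^{p-1}(\cdot,t_o-\tau)\le\rho^p\quad\text{for all dyadic }\rho\in[r,\bar r].
\]
The left-hand side is non-decreasing in $\tau$, and $\tau''(r/2)\ge2^{-p}\tau''(r)$. Any choice $\tau_k\le\tau''(r_k)$ gives $u_k\ge-R^{p/(p-1)}$ in $B_R\times[-1,1]$, for dyadic $R\ge1$ and large $k$.

\emph{First case: $\tau'(r)\le\tau''(r)$ for arbitrarily small $r$.} Starting from such an $r$, keep halving it as long as $\tau'(r/2)<2^{-p-1}\tau'(r)$. This preserves $\tau'\le\tau''$, and it must stop because $\tau'(r)\ge cr^p$. Take the final radius as $r_k$, and $\tau_k=\tau'(r_k)$. Then \eqref{arrival} and \eqref{mono} give \eqref{fast} with $q=2^{-p-1}$.

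\emph{Second case: $\tau''(r)<\tau'(r)$ for all small $r$.} Then $u_-\not\equiv0$, so (M1) holds and $u(\cdot,t)$ is $p$-subharmonic. For $t<t_o$, the mean of $\chi(\cdot,t)$ over small balls vanishes. Summing \eqref{good2} over dyadic scales, we get $\int_{t_2}^{t_o}\fint_{B_r}\chi\le Cr^\dl$. Hence, at time $t_o-r^{\dl/2}$, the set $[u>0]$ fills at most a fraction $Cr^{\dl/2}$ of $B_r$. The supremum estimate, applied on $n$ nested balls between $B_{r/2}$ and $B_r$, gives $u\le C_nr^{n\dl/(2p)}$ in $B_{r/2}$ up to that time. For large $n$, Lemma~\ref{speed} yields $\tau'(r/4)\le r^{\dl/2}$.

Thus $\tau''(r)\le Cr^{\dl/2}$. With $q=2^{-\dl/4}$, there are therefore $r_k\to0$ such that $\tau''(r_k/2)\le q\tau''(r_k)$. Take $\tau_k=\tau''(r_k)$. The constraint defining $\tau''(r_k/2)$ must be attained at $\rho=r_k/2$, and this gives the first part of \eqref{slow}. The second part holds because $\tau_k<\tau'(r_k)$.

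In both cases $cm_k\le\sup_{B_{r_k}}|u(\cdot,t_o-q\tau_k)|$, which tends to zero by continuity.
\end{proof}

By \eqref{scaling}, $(u_k,\chi_k)$ solves \eqref{S} with $\lm_k=\lm m_k\to0$, and the enthalpies $e_k$ are uniformly bounded.

\subsection{Compactness}

\begin{lemma}\label{compact}
Along a subsequence, there are $t_*\in[0,1]$ and a locally bounded function $U$ on $\rn\times(-1,t_*)$, $p$-subharmonic in $x$ and non-decreasing in $t$, with the following properties. For $t_*<t<1$, $u_k\to+\infty$ locally uniformly. For $t<t_*$, $u_k\to U$ and $\A(Du_k)\to\A(DU)$ in $L^1_{\rm loc}$. Finally, for every $x$ and $-1<t'<t<t_*$,
\begin{equation}\label{sandwich}
U(x,t')\le\liminf_{k\to\infty,\,y\to x}u_k(y,t)\le\limsup_{k\to\infty,\,y\to x}u_k(y,t)\le U(x,t).
\end{equation}
\end{lemma}

\begin{proof}
We may argue with $v_k=\exp(K\tau_kt)u_k$, which is non-decreasing in $t$. By \eqref{mono} and the bound on $e_k$, the measure $\mu_k=\Delta_pv_k+C\tau_k$ is non-negative, and
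\begin{equation}\label{mass}
\mu_k\big(A\times(-1,1)\big)\le C|A|\quad\text{for Borel sets }A.
\end{equation}

\emph{Step 1. A De Giorgi-type estimate.} Fix $l\in\mathbb R$, $\gamma>0$, times $-1<t'<t<1$, and a bounded region. We claim that there is $\eta>0$ such that, for all balls $B_\rho$ in this region,
\begin{equation}\label{DG}
|[v_k(\cdot,t')<l]\cap B_\rho|\le\eta|B_\rho|\quad\Longrightarrow\quad v_k(\cdot,t)\ge l-\gamma\ \text{ in }B_{\rho/2}.
\end{equation}
Put $l_n=l-\gamma+2^{-n}\gamma$, $s_n=t-2^{-n}(t-t')$ and $\rho_n=\frac12\rho(1+2^{-n})$. Let $Y_n=\rho^{-N}|[v_k(\cdot,s_n)<l_n]\cap B_{\rho_n}|$ and $w=(l_n-v_k)_+$, and let $\zeta$ be a cutoff function between $B_{\rho_{n+1}}$ and $B_{\rho_n}$. The function $w$ is bounded and non-increasing in time. Testing with $w\zeta^p$ and using \eqref{mass},
\begin{equation}\label{energy}
\int_{s_n}^{s_{n+1}}\!\!\int|D(w\zeta)|^p\le C\iint w^p|D\zeta|^p+C\iint w\zeta^p\,d\mu_k\le C^{n+1}\rho^{N-p}Y_n.
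\end{equation}
By H\"older's inequality, $\int|D(w\zeta)|\le C^{n+1}\rho^{N-1}Y_n$ at some time in $(s_n,s_{n+1})$. Sobolev's inequality at that time and monotonicity give $Y_{n+1}\le C^{n+1}Y_n^{1+1/N}$. This proves \eqref{DG}.

\emph{Step 2. The time $t_*$.} Pass to a subsequence along which $\sup_{B_R}v_k(\cdot,t)$ has a limit, possibly infinite, for all rational $R,t$. Suppose that one of these limits is infinite, and let $t'>t$. By \eqref{mass}, at some time $s_k\in(t,t')$ the slice of $\mu_k$ has bounded mass in $B_{2R}$. Let $W_k\ge v_k(\cdot,s_k)$ solve $\Delta_pW_k=-C\tau_k$ in $B_{2R}$, with the same boundary values. By Harnack's inequality, $\inf_{B_R}W_k\to\infty$. Testing the difference of the equations with $\min\{W_k-v_k,j\}$ gives
\[
|[W_k-v_k(\cdot,s_k)>j]|\le Cj^{1-p}.
\]
So $v_k(\cdot,t')\to\infty$ in measure on $B_R$, and likewise on all larger balls. By \eqref{DG}, the convergence is locally uniform at later times. Let $t_*$ be the infimum of such $t$, or $1$ if there is none. Since $u_k(0,t)\le0$ for $t<0$, we have $t_*\ge0$.

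\emph{Step 3. The limit.} For $t<t_*$, the functions $v_k(\cdot,t)$ are bounded in $L^\infty_{\rm loc}\cap W^{1,p}_{\rm loc}$. By monotonicity and Helly's selection argument, a subsequence converges in $L^p_{\rm loc}$ for every such $t$. The gradients converge in $L^{p-1}_{\rm loc}$, because the measures $\Delta_pv_k(\cdot,t)$ are locally bounded \cite{BM}. Let $U(\cdot,t)$ be the $p$-subharmonic representative of the limit. The last inequality in \eqref{sandwich} follows from the supremum estimate and upper semicontinuity. The first follows from \eqref{DG} with small $\rho$, since $x$ is a Lebesgue point of $U(\cdot,t')$.
\end{proof}

We may also assume that $\chi_k\rightharpoonup\chi_\infty$. Then, for $t<t_*$,
\begin{equation}\label{HS}
\pl_t\chi_\infty=\Delta_pU.
\end{equation}

\subsection{The limit is planar}
Since $r_k^p\le\tau_k\le1$, the delays $2^{-j}q_l$ with $\tau_k\le2^{-j}<2\tau_k$ occur in \eqref{good1}, for each $l$ and large $k$. Recall the expansion of $t-\mathsf t$ in \S\ref{delay}. Along a subsequence, we obtain countable dense sets of translations $h\in\rn$ and of rescaled delays $\sig\ge0$, including $\sig=0$, with the following property. The rescaled sub-solutions
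\[
\tilde u_k(x,t)=\Lambda_k(t)\,u_k(x+h,\mathsf t_k(t)),\qquad\Lambda_k\to1,\quad\mathsf t_k\to t-\sig\ \text{ in }C^1,
\]
with enthalpies $f_k$, satisfy
\begin{equation}\label{zero}
\m_k=\dvg\big(\one_{[\tilde u_k>u_k]}(\A(D\tilde u_k)-\A(Du_k))\big)-\pl_t(f_k-e_k)_+\to0\quad\text{locally as measures}.
\end{equation}
From now on $h$ and $\sig$ are taken in these sets. Put $\tilde U(x,t)=U(x+h,t-\sig)$. For $\sig-1<t<t_*$, the flux in \eqref{zero} converges in $L^1_{\rm loc}$ to
\[
\mathbf F=\one_{[\tilde U>U]}(\A(D\tilde U)-\A(DU)),
\]
because $D\tilde U=DU$ a.e.\ on $[\tilde U=U]$.

The sets
\[
P^+(t)=\bigcup_{t'<t}[U(\cdot,t')>0],\qquad P^-(t)=[U(\cdot,t)<0]
\]
are open, by \eqref{sandwich} and upper semicontinuity. Discard the countably many times at which $t\mapsto U(\cdot,t)$ is discontinuous in $L^1_{\rm loc}$. At the remaining times, $U(\cdot,t+)=U(\cdot,t)$ everywhere, and the set
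\[
\mathcal N(t)=[U(\cdot,t-)<U(\cdot,t)]
\]
has zero $p$-capacity. By \eqref{sandwich}, each point of $P^\pm(t)\times\{t\}$ has a space-time neighbourhood in which $\pm u_k>0$ for large $k$. Where $u_k$ and $\tilde u_k$ have the same strict sign, $f_k-e_k=\lm_k(\tilde u_k-u_k)\to0$. By \eqref{HS} and \eqref{zero}, for a.e.\ $t$, the function $U(\cdot,t)$ is $p$-harmonic, hence $C^1$, in $P^\pm(t)$, and
\[
\dvg\mathbf F(\cdot,t)=0\quad\text{in }P^\pm(t)\cap(P^\pm(t-\sig)-h).
\]
Where $DU\ne0$, this is a linear, locally uniformly elliptic equation for $(\tilde U-U)_+$. The strong maximum principle gives the \emph{no-crossing property}: in a connected open subset of either intersection in which $DU\ne0$, the difference $\tilde U-U$ cannot take both signs.

Take $\sig=0$ and small $h$. In a ball where $DU\ne0$, no directional derivative of $U$ takes both signs, so the direction of $DU$ is constant. Being $p$-harmonic, $U$ is affine there. By the continuity of $DU$, the function $U(\cdot,t)$ equals an affine function $\ell$ on each component $O$ of $P^\pm(t)$.

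Next we show that $\pl O\cap[\pm\ell>0]\subset\mathcal N(t)$. For the sign $+$, such a point has $U(x,t)\ge\ell(x)>0\ge U(x,t-)$. For the sign $-$, \eqref{sandwich} gives $U(x,t-)\le\ell(x)<0\le U(x,t)$. Hence $O$ is the whole set $[\pm\ell>0]$, up to a set of zero capacity. Therefore there are at most two components, and if there are two, they are opposite half-spaces. Elsewhere $U(\cdot,t)=0$ a.e. So $U(\cdot,t)$ is a piecewise affine function of one variable. It is convex, because it is $p$-subharmonic.

Two positive half-spaces cannot occur. Indeed, a large translation makes them overlap in a slab, in which $\tilde U-U$ changes sign. Thus, for a.e.\ $t$, either $U(\cdot,t)$ is constant or
\begin{equation}\label{wedge}
U=a_+(t)\big(x\cdot\n-s(t)\big)_+-a_-(t)\big(x\cdot\n-s(t)\big)_-,\qquad a_+>0,\quad a_-\ge0.
\end{equation}

By \eqref{sandwich}, $U(0,t)\le0$ for $t<0$. Under \eqref{fast}, constants are therefore excluded for $-q<t<0$, and we put $J=(-q,t_*)$. Under \eqref{slow}, constants are excluded and $a_->0$ for $-1<t<-q$, and we put $J=(-1,t_*)$. Since $U$ is non-decreasing in time, \eqref{wedge} holds for a.e.\ $t\in J$, with a fixed $\n$. Moreover $a_+$ is non-decreasing, and $a_-$ and $s$ are non-increasing.

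\subsection{The slopes are constant}
If $a_+(t-\sig)<a_+(t)$, take $h\cdot\n$ large. Then $\tilde U-U$ is positive near the front of $U$ and negative far inside the liquid, against the no-crossing property. So $a_+$ is constant on $J$. The same argument in the solid shows that $a_-$ is constant as long as it is positive.

Suppose that $a_-$ drops to zero at a time $t'\in J$. Fix a small $\sig>0$, and a half-space $\mathcal H$ contained in $[x\cdot\n<s(t)]$ for a.e.\ $t\in J$ before $t'+\sig$. In $\mathcal H$ we have $\chi_\infty=0$ before $t'$, and $\Delta_pU=0$ before $t'+\sig$. By \eqref{HS}, $\chi_k\to0$ in $L^1_{\rm loc}(\mathcal H\times(t',t'+\sig))$, and $U=0$ in this set. Choose $h$ so that the front of $\tilde U$ lies in it. There,
\[
(f_k-e_k)_+\to\one_{[\tilde U>0]},\qquad\pl_t\one_{[\tilde U>0]}=\Delta_p\tilde U,\qquad\mathbf F=\A(D\tilde U_+).
\]
Then \eqref{zero} gives $0=\Delta_p\tilde U_+-\Delta_p\tilde U=\Delta_p\tilde U_-$. This is false, since $a_-(t-\sig)>0$. So $a_-$ is constant on $J$ as well.

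It follows that, for a.e.\ $t\in J$,
\begin{equation}\label{clear}
\text{on each compact subset of }B_1\cap[x\cdot\n<s(t)],\quad\chi_k=0\text{ up to time $t$, for large }k.
\end{equation}
Under \eqref{slow}, this follows from $a_->0$ and \eqref{sandwich}. Under \eqref{fast}, it follows from Lemma~\ref{speed} on small balls, because $(u_k)_+\to0$ uniformly there.

\subsection{The limit exists beyond $t=0$}
Suppose that $t_*=0$. Since $s(t)\ge0$ for $t<0$, we can use \eqref{clear} in a ball $B'\Subset B_1\cap[x\cdot\n<0]$. Choose $\sig\in(0,q)$ and then $h$, so that $0<\tilde u_k\le M$ in $B'$ for $t$ near $0$, for some $M$ and all large $k$.

Test \eqref{zero} with $\xi(x)\vartheta(t)$. Here $0\le\xi\in C_o^\infty(B')$ has integral $1$, and $\vartheta$ rises from $0$ to $1$ on $(-2\eta,-\eta)$ and returns to $0$ on $(\eta,2\eta)$. For large $k$, we have $f_k-e_k\ge1$ on the first interval, by \eqref{clear}. On the second we have $f_k\le e_k$, because $u_k\to\infty$. The flux is supported in $[u_k<M]$. On this set $Du_k$ is locally bounded in $L^p$, by the computation in \eqref{energy}, and so is $D\tilde u_k$. Therefore
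\[
\m_k(\xi\vartheta)\ge1-C\eta^{1/p},
\]
which contradicts \eqref{zero} for small $\eta$. Hence $t_*>0$.

\subsection{Conclusion}
By \eqref{clear} and the definition of $t_o$, we have $s(t)\le0$ for $t>0$. In $B_1\times J$ we have $\chi_\infty=\one_{[x\cdot\n>s(t)]}$. So \eqref{HS} shows that $s$ is continuous at $0$, and that $s(t)=-(a_+^{p-1}-a_-^{p-1})t$ for small $|t|$. By \eqref{sandwich} and monotonicity in time, $u_k\to U$ uniformly near the origin.

In view of \eqref{clear} and $\lm_k\to0$, Proposition~\ref{flat} applies to $u_k$ for large $k$, after a rotation and a fixed dilation. So all points of $\Gamma$ near $(x_o,t_o)$ are regular.

It remains to consider later times. If $u(x_o,t)>0$ for all $t>t_o$, there is no other point of $\Gamma$ over $x_o$. Otherwise, by \eqref{mono}, $\Gamma$ contains a segment $\{x_o\}\times[t_o,t']$ with $t'>t_o$. Then $x_o$ lies on the regular part of the interface at some rational time. Such points are contained in countably many $C^1$ hypersurfaces of $\rn$. Hence the projection of $\Sigma\cap(B\times I)$ has dimension at most $N-1+\dl$. The example attaining the bound is given in \S\ref{sharp}. \qed

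\section{The Cauchy problem}\label{S6}

\subsection{Proof of Theorem~\ref{cauchy}}
\textbf{(I)} The barrier of Lemma~\ref{speed}, started at $t=0$, shows that $\Omega\supset\rn\setminus\operatorname{supp}e_o$. Since $\pl_t\chi\ge0$, near a point where $u>0$ the equation $\lm\pl_tu=\Delta_pu$ holds at all later times. Hence $u$ stays positive at that point; see \cite[Lemma~3.2]{GLU}.

We now use the scaling argument of B\'enilan and Crandall \cite{BC}. For $0<\gamma<1$, the function $v=\gamma u(x,\gamma^{p-2}t)$ satisfies $\lm\pl_tv\le\Delta_pv$, and $[v>0]\subset[u>0]$. So $u$ solves the $p$-Laplace equation near the support of $(v-u-\eta)_+$, for every $\eta>0$. Testing with this function gives $v\le u$. Thus
\[
\pl_tu\ge-\frac{u}{(p-2)t},
\]
and (M2) holds.

\textbf{(II)} For $c$ small and $C$ large, the temperature $(1-Ct)(g+ct)_+$, with liquid fraction $\one_{[g+ct>0]}$, is a sub-solution for a short time. Indeed, near $[g=0]$ we use that $|Dg|$ and $\Delta_pg$ are positive, and elsewhere the term $-Cg$ in the time derivative dominates. By comparison, for small $\sig$ and $|h|\le c'\sig$,
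\[
u(x,\sig)\ge(1-C\sig)g_+(x+h),\qquad\chi(x,\sig)\ge\one_{[g>0]}(x+h).
\]
For $h=0$, the argument in (I) gives $u(x,t+\sig)\ge\gamma u(x,\gamma^{p-2}t)$ with $\gamma=1-C\sig$. So (M2) holds with $K=C$ down to $t=0$, and we may take $t_1=0$ in \S\ref{delay}. By comparison, $u_{C\sig}(x+h,t)\le u(x,t+\sig)$.

Consequently, $u(x+h,t)>0$ implies $u(x,t+C'|h|)>0$, as long as this time is before $T$. So $\Gamma$ is contained in the graph of a Lipschitz function of $x$, defined on $\Omega$. Theorem~\ref{main} gives $\dim_{\mathcal H}\Sigma\le N-1$. The statement on slices follows from Eilenberg's inequality
\[
\int^*\mathcal H^{d-1}(\Sigma\cap[t=\tau])\,d\tau\le C\,\mathcal H^d(\Sigma)=0,\qquad d>N-1.
\]
\qed

\subsection{Sharpness}\label{sharp}
Take liquid at temperature $1$ in $B_4$, except in the shell $2\le|x|\le2+d$, and solid at temperature $0$ elsewhere. The Cauchy problem has a continuous solution, obtained by regularization \cite{Urb,BKU}. It is radial by comparison, and melting by Theorem~\ref{cauchy}.

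Place sub-solutions of the form $(1-Ct)(g+ct)_+$ on either side of the shell. They show that both boundary spheres melt at once and, if $d$ is small, that the whole shell melts in finite time. By Lemma~\ref{speed}, this time is positive. At the last time at which $u$ vanishes in the shell, it vanishes on a sphere inside the open shell. The points of this sphere belong to $\Gamma$. They are singular, because no solid is left near them at later times. So the bound in Theorem~\ref{main} is attained.

\appendix

\section{Solutions close to a linear function}

Let $0\le a\le C_o$, let $\eps>0$ be small, and put $b=a+\eps$ and $\mathcal Q_\rho=B_\rho\times(-2^{1-p}\lm\rho^2b^{2-p},0]$. Here ``solution'' refers to the equation $\lm\pl_tv=\Delta_pv$. The constants depend on $\{N,p,C_o\}$, and $\alpha_o=\alpha_o(N,p)\in(0,1)$.

\begin{lemma}\label{A1}
Let $v$ be a solution in $\mathcal Q_1$ with $|v-ax_N|\le C_o\eps$. Then $Dv-a\mathbf e_N$ has $C^{\alpha_o}$ norm at most $C\eps$ in $\mathcal Q_{3/4}$, in the variables $(x,b^{p-2}t/\lm)$. If $\eps/a$ is small, the same holds for every $C^n$ norm.
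\end{lemma}

\begin{proof}
In these variables, $v/b$ is a bounded solution with $\lm=1$. By the theorem of DiBenedetto and Friedman \cite[Chapters~VIII and IX]{DB}, its gradient has bounded $C^{\alpha_o}$ norm in the interior. This suffices if $\eps/b$ is bounded below. If $\eps/b$ is small, interpolation gives $|Dv/b-\mathbf e_N|\le\frac12$. Then $v-ax_N$ solves a uniformly parabolic linear equation with H\"older coefficients, and we conclude by iterating the Schauder estimates.
\end{proof}

\begin{lemma}\label{A2}
Let $v\ge0$ be a sub-solution, continuous on $\overline{\mathcal Q}_1$, with $|v-a(x_N)_+|\le C_o\eps$. Assume that $v$ is a solution for $x_N>2\eps$ and vanishes for $x_N<-2\eps$. Then
\[
(a-C\eps)_+(x_N-2\eps)_+\le v\le(a+C\eps)(x_N+2\eps)_+\quad\text{in }\mathcal Q_{1/2}.
\]
Moreover, there is $\hat a\ge0$, with $|\hat a-a|\le C\eps$, such that
\[
|v-\hat a(x_N)_+|\le C\eps(\rho^{1+\alpha_o}+b)\quad\text{in }\mathcal Q_\rho,\quad\text{for }\rho\le\tfrac14.
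\]
\end{lemma}

\begin{proof}
The Dirichlet problem with continuous data is solvable in cylinders with convex base \cite{KL}. Let $v_1$ be the solution in $\mathcal Q_1\cap[x_N>2\eps]$ with data $(v-C\eps)_+$. Let $v_2$ be the solution in $\mathcal Q_1\cap[x_N>-2\eps]$ with data $v$. Both vanish on the flat part of the boundary. By comparison, $v_1\le v\le v_2$ and $|v_i-ax_N|\le C\eps$. Lemma~\ref{A1}, applied to their odd reflections, gives the first claim.

Let $v_3$ be the solution in $\mathcal Q_{1/2}\cap[x_N>-2\eps]$ with data $v$. Then $v\le v_3\le(a+C\eps)(x_N+2\eps)$. So $v_3-v\le Cb\eps$ for $|x_N|\le2\eps$, and hence everywhere, by comparison. Apply Lemma~\ref{A1} to the odd reflection of $v_3$, and take $\hat a=\pl_{x_N}v_3(-2\eps\mathbf e_N,0)$.
\end{proof}

\section{Barriers for a weak phase}\label{AB}

We construct the profiles used in Step 3 of the proof of Lemma~\ref{improve}. Write $a=a_-(t)\le\dl$ and $b=a+\eps$. The function $z=-w(x,t)\in[0,1]$ satisfies $|Dz|\ge1$, $|\pl_tz|\le C$ and $|\Delta_pz|\le C_L\eps$. If $\Psi(z,a)$ vanishes at $z=0$ and is non-decreasing in both variables, then
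\[
\lm\pl_t\Psi-\Delta_p\Psi=\lm a'\Psi_a+\lm\Psi_z\pl_tz-\Psi_z^{p-1}\Delta_pz-|Dz|^p(\Psi_z^{p-1})_z.
\]
By \eqref{F2}, a concave $\Psi$ is a super-solution, and a convex $\Psi$ a sub-solution, provided that
\begin{equation}\label{B1}
\eps b^{p-2}\Psi_a+C\eps^p\Psi_z+C_L\eps\Psi_z^{p-1}\le\big|(\Psi_z^{p-1})_z\big|.
\end{equation}
We take $M$ large in terms of $L$, and then $\eps,\dl$ small, so that $\Psi_z\le1$ below.

Define $\overline\Psi_z=a+M\eps(2-z)$. Then $b\le\overline\Psi_z$ and $\overline\Psi_a\le1$. The right-hand side of \eqref{B1} is $(p-1)M\eps\overline\Psi_z^{p-2}$, so \eqref{B1} holds.

The sub-solution must be able to start from zero as $a$ grows. Define
\[
\underline\Psi_z=M\eps\,\gamma(\varsigma),\qquad\varsigma=z+\frac a{M\eps}-3,\qquad
\gamma(\varsigma)=\begin{cases}\varsigma_+^{1/(p-2)},&\varsigma\le1,\\ \varsigma,&\varsigma\ge1.\end{cases}
\]
Then $\underline\Psi_z^{p-1}$ is Lipschitz in $z$, and $\underline\Psi_a=\gamma(\varsigma)-\gamma(\varsigma-z)$. For $\varsigma\le0$, all terms in \eqref{B1} vanish. For $0<\varsigma<1$, we have $b\le5M\eps$ and $\underline\Psi_a\le\gamma$, while the right-hand side is at least $(M\eps)^{p-1}\gamma$. For $\varsigma>1$, we have $b\le5\underline\Psi_z$ and $\underline\Psi_a\le2$, while the right-hand side is $(p-1)M\eps\underline\Psi_z^{p-2}$. So \eqref{B1} holds in all cases. Finally, \eqref{profiles} follows from $\varsigma-1\le\gamma(\varsigma)\le(\varsigma+1)\one_{\{\varsigma>0\}}$.

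\end{document}
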